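\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\di}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fV}{\mathfrak V}
\newcommand{\pA}{p_{\mathbf A}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dg}{\mathrm d}
\newcommand{\od}{\mathrm{od}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Adiabatic screening and the Adler--Wiser formula]{Adiabatic screening and the Adler--Wiser formula for Hartree crystals}
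\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite insulating crystal is studied in the time-dependent Hartree model with Coulomb interaction. It is driven by an electric field of strength $\eps$, which extends over a distance $L$ and is switched on over a time $1/\eps$. We show that the self-consistent potential obeys macroscopic electrostatics with the Adler--Wiser dielectric tensor, up to a relative error $O(\eps+1/L)$, however large the voltage $\eps L$ is. The Hall current is the Kubo--St\v{r}eda conductivity times the screened field. The proof combines a self-consistent form of Nenciu's expansion with a relative energy estimate that is uniform in $L$.
\end{abstract}
\maketitle

\section{Introduction}

This paper derives the linear theory of dielectric screening from the nonlinear quantum dynamics of an insulating crystal. The standard formula for the dielectric tensor is due to Adler and Wiser \cite{Ad,Wi}. It comes from first order perturbation theory for the Hartree equation, that is, from the random phase approximation. We keep the full equation, with a Coulomb interaction of arbitrary strength, and show that the formula describes its solutions even when the applied voltage is far larger than the band gap.

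The crystal at rest is described by the operator
\[
H_0=\pA^2+V_{\rm per},\qquad \pA=-\im\nabla-\mathbf A,
\]
on $L^2(\R^3)$, where $\mathbf A$ and $V_{\rm per}$ are real, smooth and $\Z^3$-periodic. The potential $V_{\rm per}$ accounts for the smeared nuclei and for the mean field of the unperturbed electrons, see \cite{CDL}. We put the Fermi energy at $0$ and assume that it lies in a spectral gap. The Fermi sea is $P_0=\chi(H_0<0)$. In an external field the density matrix evolves according to
\begin{equation}\label{hartree}
\im\partial_t\gamma=[H_0+\Phi,\gamma],\qquad
\Phi=\eps L\,U(\eps t,x/L)+\lambda(-\Delta)^{-1}\rho_{\gamma-P_0},\qquad \gamma(0)=P_0 .
\end{equation}
Here $\rho_A(x)=A(x,x)$, the coupling $\lambda>0$ is arbitrary, and $U$ is a smooth profile that vanishes at negative times. The applied field has size $\eps$, occupies a region of diameter $L$, and produces a voltage of order $\eps L$.

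Perturbation theory requires the potential to be small compared with the gap, so that $\eps L\ll1$. The field is thus removed before the sample is allowed to grow, an instance of the difficulty with linear response raised by van Kampen \cite{VK}. An ordinary capacitor is in the opposite regime. There, occupied levels on one side lie above empty levels on the other, the operator $H_0+\Phi$ need not have a gap, and the polarized state is at best metastable \cite{N91,SIV}. It has to be singled out by the dynamics.

Let $\kappa$ be the Adler--Wiser tensor, defined in \eqref{kappa} below, and let $V$ solve the macroscopic Poisson equation
\begin{equation}\label{poisson}
\dv(\kappa\nabla V)=\Delta U .
\end{equation}
We will prove that for all $\eps\le1$, $L\ge1$ and $t\le T/\eps$,
\begin{equation}\label{main}
\Big\|\frac{1}{\eps L}\,\Phi(t,L\,\cdot\,)-V(\eps t,\cdot)\Big\|_{L^6(\R^3)}\le C\Big(\eps+\frac1L\Big).
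\end{equation}
No relation between $\eps$ and $L$ is imposed. In particular the thermodynamic limit may be taken first.

The strategy is the one that Elgart and Schlein \cite{ES} used to derive the Kubo formula for Landau Hamiltonians. A field of strength $\eps$ acts for a time $1/\eps$, and the state is expanded by Nenciu's method \cite{N93}. The remainder is then estimated by a priori bounds on the evolution. These cost a power of $1/\eps$, which is paid for by expanding further. Two changes are needed for \eqref{hartree}. The potential is now one of the unknowns, so a screening problem must be solved at every order. More seriously, the remainder acts back on the Hamiltonian, and Duhamel's formula gives a useless factor $\e^{C/\eps}$. We control it by an energy taken relative to the expanded state, from which the large slowly varying potential has been left out.

The closest earlier results are those of Canc\`es and Lewin \cite{CL} and of Canc\`es and Stoltz \cite{CS}, both for the Hartree model. In \cite{CL}, equation \eqref{poisson} is obtained for the static ground state when a fixed charge is spread over a length $L\to\infty$. This corresponds to $\eps=L^{-2}$, so the voltage tends to zero. In \cite{CS} the evolution is shown to be well posed in the energy space, and the Adler--Wiser formula is derived from its linear response. Effective Maxwell equations were obtained by formal asymptotics in \cite{ELY}. Large voltages have been treated for independent electrons \cite{N91,PST}. They have also been treated for lattice fermions with rapidly decaying interactions \cite{Te,BTW}, building on \cite{BDF}. Those theories exclude the Coulomb interaction, which is what produces \eqref{poisson}. The nonlinear adiabatic theorems we know of, such as \cite{FJ,LRSS}, concern a single wave function. To our knowledge, neither an adiabatic theorem for a self-consistent infinite Fermi sea nor a derivation of \eqref{poisson} at voltages above the gap was available.

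Several of our tools are borrowed. Energies relative to a fixed Fermi sea, and the identity \eqref{Zsq} that makes them positive, are used in \cite{HLS,CDL,CS,LS}. The unitary form of the adiabatic expansion appears in \cite{PST,Te}. The corrector argument in Section \ref{sec:kernel} is standard in homogenization \cite{JKO}.

Section \ref{sec:main} contains the precise statement. In Section \ref{sec:exp} we construct the expansion, state the estimates that it needs, and deduce the theorem. These estimates are proved in Sections \ref{sec:kernel} and \ref{sec:energy}.

\section{Statement of the main result}\label{sec:main}

We use the scaled time $s=\eps t\le T$, with $T$ fixed, and write a dot for $\partial_s$. Let $\dot H^1$ be the space of real $f\in L^6(\R^3)$ with $\nabla f\in L^2$, and let $\dot H^{-1}$ be its dual.

\begin{defn}
A \emph{drive} is a map $U:(-\infty,T]\to\dot H^1$ that vanishes for $s\le0$ and for which $s\mapsto\nabla U(s)$ is smooth into $H^m(\R^3)$ for every $m$. We set $U_L(s,x)=L\,U(s,x/L)$.
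\end{defn}

For example, $U$ may be the Coulomb potential of a smooth compactly supported charge that is switched on smoothly.

Operators are identified with their kernels, and $\|A\|_{H^m}$ is the norm in $H^m(\R^6)$. It is equivalent to $\|\langle p\rangle^mA\|_\HS+\|A\langle p\rangle^m\|_\HS$, where $\langle p\rangle=(1-\Delta)^{1/2}$. For $m\ge2$ the restriction $\rho_A$ to the diagonal lies in $H^{m-2}(\R^3)$, by the Sobolev trace theorem. The current and the Hartree potential of $A$ are
\[
J_A=\rho_{\pA A+A\pA},\qquad v[A]=\lambda(-\Delta)^{-1}\rho_A .
\]
Let $\cX$ be the real Banach space of self-adjoint $Q$ with norm $\|Q\|_{H^3}+\|\rho_Q\|_{\dot H^{-1}}$. A \emph{solution} of \eqref{hartree} is a family $\gamma=P_0+Q$, with $Q$ continuous into $\cX$, that satisfies the Duhamel form of
\begin{equation}\label{Qeq}
\im\eps\dot Q=[H_0,Q]+[\Phi,P_0+Q],\qquad \Phi=\eps U_L+v[Q],\qquad Q(0)=0 .
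\end{equation}

Let $R_z=(H_0-z)^{-1}$, and let $\Gamma$ be a positively oriented contour in the resolvent set that encloses the negative spectrum and no other. Put
\begin{equation}\label{T}
\cT A=-\frac1{2\pi\im}\oint_\Gamma R_zAR_z\di z,\qquad\text{so that}\qquad [H_0,\cT A]=[A,P_0].
\end{equation}
In the spectral representation of $H_0$, the map $\cT$ multiplies the $(E,E')$ matrix element by $|E-E'|^{-1}$ if $EE'<0$, and by $0$ otherwise. It therefore commutes with adjoints and is bounded and non-negative on the Hilbert--Schmidt class. By Bloch decomposition the same holds on periodic operators with the inner product $\Tr_0A^*A'$, where $\Tr_0$ is the trace per unit cell. The first order response of $P_0$ to a potential $f$ is
\[
B(f)=-\big[\cT[f,P_0],P_0\big].
\]

\begin{defn}
The \emph{Adler--Wiser tensor} is the symmetric matrix $\kappa$ with
\begin{equation}\label{kappa}
e\cdot\kappa e=\min_{f=e\cdot x+u}\Big\{\int_{[0,1]^3}|\nabla f|^2+\lambda\Tr_0\big([f,P_0]^*\,\cT[f,P_0]\big)\Big\},\qquad e\in\R^3,
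\end{equation}
where $u$ ranges over real periodic $H^1$ functions of mean zero. Let $u_j$ be the minimizer for the unit vector $e_j$, and let $B_j=B(x_j+u_j)$. The \emph{Kubo--St\v{r}eda conductivity} is
\[
\sigma_{kj}=-\im\Tr_0P_0\big[[P_0,x_k],[P_0,x_j]\big].
\]
\end{defn}

The functions $u_j$ are the local field corrections. Eliminating them in Fourier variables gives the familiar form of $\kappa$ as a Schur complement of the dielectric matrix \cite{CL}. We will see that the $u_j$ are smooth and that $\kappa\ge1$. Hence \eqref{poisson} has a unique solution $V(s)\in\dot H^1$, which is again a drive. We write
\[
a_j(s,x)=(\partial_jV)(s,x/L).
\]

The theorem below first establishes that the dynamics exists, and then that it is adiabatic to all orders. Its last two parts identify the linear response.

\begin{thm}\label{thm}
Let $H_0$ be as above, let $\lambda>0$, and let $U$ be a drive. The following hold for all $\eps\in(0,1]$, $L\ge1$ and $s\in[0,T]$, with constants that do not depend on these three parameters.
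\begin{enumerate}
\item {\rm[Well-posedness]} Equation \eqref{Qeq} has a unique solution on $[0,T]$, and $\gamma(s)$ is an orthogonal projection.
\item {\rm[Adiabatic limit]} For every $n$ there are projections $P^{(n)}(s)$ and potentials $\varphi^{(n)}(s)$, built from $U$ and finitely many of its time derivatives at time $s$, such that
\begin{equation}\label{allorders}
\|\gamma-P^{(n)}\|_{H^1}+\|\nabla(\Phi-\varphi^{(n)})\|_2\le C_n\,\eps^nL^{3/2}.
\end{equation}
\item {\rm[Dielectric response]} The bound \eqref{main} holds. Moreover,
\begin{equation}\label{response}
\Big\|\nabla\Phi-\eps\sum_ja_j(e_j+\nabla u_j)\Big\|_2+\Big\|Q-\eps\sum_ja_jB_j\Big\|_{H^1}\le C\,\eps L^{3/2}\Big(\eps+\frac1L\Big).
\end{equation}
\item {\rm[Hall current]} For every $\zeta\in C_c^\infty(\R^3;\R^3)$,
\begin{equation}\label{hall}
\Big|\frac1{L^3}\int\zeta(x/L)\cdot J_Q(s,x)\di x-\eps\int\zeta\cdot\sigma\nabla V(s)\Big|\le C_\zeta\,\eps\Big(\eps+\frac1L\Big).
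\end{equation}
\end{enumerate}
\end{thm}

\noindent\emph{Remarks.}
\begin{enumerate}
\item The applied field has $L^2$ norm of order $\eps L^{3/2}$. So \eqref{allorders} is an estimate per unit volume, and the relative error in \eqref{response} is $O(\eps+1/L)$. If $L$ is at most a power of $1/\eps$, the right side of \eqref{allorders} itself can be made smaller than any power of $\eps$.
\item In \eqref{hall} the interaction enters only through the replacement of $U$ by $V$. The local fields change $\kappa$, but they do not change $\sigma$.
\item We do not treat exchange terms, point nuclei, or times much longer than $1/\eps$.
\end{enumerate}

Throughout, $C$ denotes a constant that may change from line to line. It may depend on $H_0$, $\lambda$, $U$, $T$ and the order of the expansion, but not on $\eps$, $L$ or $s$.

\section{Asymptotic expansion for $\gamma$ and the response formulas}\label{sec:exp}

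In Nenciu's scheme one cancels the error order by order, inverting the commutator with $H_0$ by the contour integral \eqref{T}. We do this for the state and the potential together.

First we need norms in which products of slowly varying quantities stay under control as $L\to\infty$. Let $\tau_j$ be translation by $e_j$, acting on kernels in both variables, and put $\delta_j=L(\tau_j-1)$. This is a derivative in the macroscopic position that ignores the periodic structure. For a kernel depending smoothly on $s\le T$, let
\[
\|A\|_m=L^{-3/2}\max\ \sup_s\big\|(x-y)^\mu\,\partial_s^l\,\delta^\alpha\,\partial_{x,y}^\beta A\big\|_{L^2(\R^6)},
\]
where the maximum is over $|\mu|+l+|\alpha|+|\beta|\le m$. Define $|A|_m$ in the same way, with the $L^\infty$ norm and without the factor $L^{-3/2}$. We use three classes of families indexed by $(\eps,L)$, in which all bounds are uniform in $\eps$, $L$ and $s$:
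\begin{itemize}
\item $A\in\fA$ if $\|A\|_m$ is bounded for each $m$;
\item $A\in\fB$ if $|A|_m$ is bounded for each $m$;
\item $f\in\fV$ if $f(s)\in\dot H^1$ and $L^{-3/2}\|\partial_s^l\delta^\alpha\nabla f\|_{H^m}$ is bounded for each $l,\alpha,m$.
\end{itemize}
Note that $U_L\in\fV$. An element of $\fV$ may be as large as $L$, so it must enter every quantitative estimate through its gradient.

\begin{prop}[Kernel bounds]\label{p:kernel}\leavevmode
\begin{enumerate}
\item[a)] $\fB$ is an algebra that contains $P_0$, and $\fA$ is a two-sided ideal in it. Elements of $\fB$ are uniformly bounded on each $H^m(\R^3)$. Both classes are preserved by $\cT$, and by left or right multiplication with $\pA$, $H_0$ and $R_z$, $z\in\Gamma$. If $S\in\eps^k\fA$, then $\e^{\im\theta S}-1-\im\theta S\in\eps^{2k}\fA$, uniformly for $|\theta|\le1$.
\item[b)] If $f\in\fV$, then $\|\nabla f\|_\infty\le C$ and $[f,\fB]\subset\fA$. For any $f\in\dot H^1$, $A\in\fB$ and $m\ge1$,
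\begin{equation}\label{comm}
\|[f,A]\|_{H^m}\le C|A|_{m+3}\|\nabla f\|_{H^{m-1}} .
\end{equation}
\item[c)] If $A\in\fA$ and $A'\in\fB$ are self-adjoint, then $v[\im[A,A']]\in\fV$.
\item[d)] If $A'\in\fB$ and $m\ge0$, then $\|\rho_{AA'}\|_{H^m}+\|\rho_{A'A}\|_{H^m}\le C\|A\|_{H^m}$ for every kernel $A$, where $\rho_{AA'}(x)=\int A(x,y)A'(y,x)\di y$.
\end{enumerate}
\end{prop}

Part c) is what tames the long range of the Coulomb potential. A commutator only moves charge, so its density is a divergence. The next statement solves the linear screening problem.

\begin{prop}[Inversion of the screening operator]\label{p:screen}
For every $r\in\dot H^1$ the equation
\begin{equation}\label{screen}
f-v[B(f)]=r
\end{equation}
has a unique solution $f\in\dot H^1$. If $r\in\fV$, then $f\in\fV$. The minimizers $u_j$ in \eqref{kappa} exist, are unique and are smooth, and $\kappa\ge1$.
\end{prop}

Let $f_1\in\fV$ be the solution of \eqref{screen} for $r=U_L$. Given a unitary $W\in1+\eps\fA$ and a potential $\varphi\in\eps\fV$, set
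\[
P=WP_0W^*,\qquad \widetilde H=W^*(H_0+\varphi)W-\im\eps W^*\dot W .
\]
By Proposition \ref{p:kernel},
\begin{equation}\label{Y}
\widetilde H=H_0+\varphi+Y,\qquad Y=W^*[H_0+\varphi,W]-\im\eps W^*\dot W\in\eps\fA .
\end{equation}
We measure the failure of $(P,\varphi)$ to solve the Hartree equation by two defects,
\[
D=[\widetilde H,P_0],\qquad r=\eps U_L+v[P-P_0]-\varphi .
\]
The first is the defect in the evolution equation, since
\begin{equation}\label{Peq}
\im\eps\dot P=[H_0+\varphi,P]-WDW^* .
\end{equation}

\begin{prop}[Self-consistent expansion]\label{p:exp}
For every $n\ge2$ there are $W$ and $\varphi$ as above such that $D\in\eps^n\fA$ and $r\in\eps^n\fV$. They depend only on $U$ and finitely many of its time derivatives at the same time. For $s\le0$ we have $W=1$ and $\varphi=0$. Moreover,
\begin{equation}\label{first}
\varphi-\eps f_1\in\eps^2\fV,\qquad P-P_0-\eps B(f_1)\in\eps^2\fA .
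\end{equation}
\end{prop}

\begin{proof}
We start from $W=1$ and $\varphi=0$, for which $D=0$ and $r=\eps U_L$. Suppose that $D\in\eps^k\fA$ and $r\in\eps^k\fV$ for some $k\ge1$. The operator $S_0=\im\cT D\in\eps^k\fA$ is self-adjoint. By Propositions \ref{p:kernel} c) and \ref{p:screen} there is $f\in\eps^k\fV$ with
\[
f-v[B(f)]=r+v[\im[S_0,P_0]] .
\]
Define
\[
S=\im\cT\big(D+[f,P_0]\big)\in\eps^k\fA,\qquad W'=W\e^{\im S},\qquad \varphi'=\varphi+f .
\]
Since $\im[S,P_0]=\im[S_0,P_0]+B(f)$, the choice of $f$ means that
\begin{equation}\label{choice}
r+v[\im[S,P_0]]-f=0 .
\end{equation}

The new transformed Hamiltonian is
\[
\widetilde H'=\e^{-\im S}(\widetilde H+W^*fW)\e^{\im S}-\im\eps\,\e^{-\im S}\partial_s\e^{\im S}.
\]
The operators $[f,W]$, $[\varphi+f+Y,\e^{\im S}]$ and $\eps\partial_s\e^{\im S}$ all lie in $\eps^{k+1}\fA$. Therefore
\[
\widetilde H'=\widetilde H+f+\im[H_0,S]\quad\text{modulo }\eps^{k+1}\fA .
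\]
The operator $A=D+[f,P_0]$ is off-diagonal with respect to $P_0$, so that $[[A,P_0],P_0]=A$. By \eqref{T}, $[\im[H_0,S],P_0]=-A$. It follows that $D'\in\eps^{k+1}\fA$.

Next, put $P_\theta=W\e^{\im\theta S}P_0\e^{-\im\theta S}W^*\in P_0+\eps\fA$. Then $\partial_\theta P_\theta=\im[WSW^*,P_\theta]$, and hence
\[
P'-P-\im[S,P_0]=\int_0^1\big(\im[WSW^*-S,P_\theta]+\im[S,P_\theta-P_0]\big)\di\theta .
\]
By Proposition \ref{p:kernel} c), the Hartree potential of the right side lies in $\eps^{k+1}\fV$. Together with \eqref{choice} this gives $r'\in\eps^{k+1}\fV$, which closes the induction.

The first step has $f=\eps f_1$ and $\im[S,P_0]=\eps B(f_1)$. Later steps contribute terms of order $\eps^2$ or higher, which proves \eqref{first}. Every operation used is local in time, and the remaining claims follow.
\end{proof}

The first order term carries the response coefficients, and its behavior for large $L$ is described next. Put
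\[
F_j=e_j+\nabla u_j,\qquad f^\sharp=L\,V(s,x/L)+\sum_ja_ju_j .
\]

\begin{prop}[Macroscopic limit of the first order term]\label{p:macro}
We have
\[
\|\nabla(f_1-f^\sharp)\|_2+\Big\|\nabla f_1-\sum_ja_jF_j\Big\|_2\le CL^{1/2}.
\]
Moreover, there is a kernel $A_1$ with $\|A_1\|_{H^1}\le CL^{1/2}$ such that
\[
B(f_1)-\sum_ja_jB_j-[A_1,P_0]\in L^{-1}\fA .
\]
\end{prop}

It remains to show that the true solution stays close to $P$. The energy of $\gamma$ relative to $P$ need not be positive when the voltage is large, because an electron and a hole can gain energy by moving apart. We therefore leave out the potential $\varphi$. What remains is positive but no longer conserved. Its rate of change is essentially the work done by the field on the excitations. The field is of order $\eps$ and acts for a time of order $1/\eps$, so this work changes the energy only by a bounded factor.

\begin{prop}[Control of the remainder]\label{p:energy}
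Equation \eqref{Qeq} has a unique solution on $[0,T]$, and $\gamma$ is an orthogonal projection. If $P$ and $\varphi$ are those of Proposition \ref{p:exp}, then
\[
\|\gamma-P\|_{H^1}+\|\nabla(\Phi-\varphi)\|_2\le C_n\,\eps^{n-1}L^{3/2}.
\]
\end{prop}

Because one power of $\eps$ is lost here, the first order term alone cannot justify the linear response. We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{thm}]
Parts (1) and (2) follow from Propositions \ref{p:exp} and \ref{p:energy}, used with $n+1$ in place of $n$.

Part (3): Take $P$ and $\varphi$ from part (2) with $n=2$. Combining \eqref{allorders}, \eqref{first} and Proposition \ref{p:macro} gives \eqref{response}. It also gives, by Sobolev's inequality,
\[
\|\Phi-\eps f^\sharp\|_6\le C\|\nabla(\Phi-\eps f^\sharp)\|_2\le C\eps L^{3/2}(\eps+L^{-1}).
\]
Now use $\|g(L\,\cdot)\|_6=L^{-1/2}\|g\|_6$ and divide by $\eps L$. The term $\sum_j a_ju_j$ contributes $O(1/L)$, and \eqref{main} follows.

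Part (4): Write $\zeta_L=\zeta(x/L)$ and $X=\gamma-P$. Since $\gamma$ and $P$ are projections, $X=PX+XP+X^2$. Proposition \ref{p:kernel} d) gives
\[
\|J_{AA'}\|_2+\|J_{A'A}\|_2\le C\|A\|_{H^1}\qquad(A'\in\fB),
\]
and the Cauchy--Schwarz inequality gives $\|J_{X^2}\|_{L^1}\le C\|X\|_{H^1}^2$. So $X$ contributes at most $C\eps^2L^3$ to $\int\zeta_L\cdot J_Q$.

Elements of $\fA$ have currents of $L^2$ norm at most $CL^{3/2}$. Also $\|J_{a_jB_j}-a_jJ_{B_j}\|_2\le C\|\nabla a_j\|_2\le CL^{1/2}$. By \eqref{first} and Proposition \ref{p:macro}, we may therefore replace $J_Q$ by $\eps\sum_ja_jJ_{B_j}$, at a cost $C\eps(\eps+L^{-1})L^3$. By Poincar\'e's inequality on each cell, replacing the periodic field $J_{B_j}$ by its mean costs at most $C\eps L^2$.

The $k$-th component of that mean is $\Tr_0(\im[H_0,x_k]B_j)$. Put $N_k=[x_k,P_0]\in\fB$. The operator $B_j$ is off-diagonal, and the off-diagonal part of $[H_0,x_k]$ is $[H_0,[N_k,P_0]]$. By \eqref{T}, $[H_0,B_j]=-[x_j+u_j,P_0]$. Cyclicity of $\Tr_0$ then gives
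\[
\Tr_0(\im[H_0,x_k]B_j)=\im\Tr_0\big([N_k,P_0]\,N_j\big)+\im\Tr_0\big([N_k,P_0]\,[u_j,P_0]\big).
\]
The first term equals $-\im\Tr_0P_0[N_k,N_j]=\sigma_{kj}$. The second equals $-\im\Tr_0(N_ku_j)$, which is zero because the kernel of $N_k$ vanishes on the diagonal. This proves \eqref{hall}.
\end{proof}

\section{Kernel bounds and screening estimates}\label{sec:kernel}

This section proves Propositions \ref{p:kernel}, \ref{p:screen} and \ref{p:macro}.

\begin{proof}[Proof of Proposition \ref{p:kernel}]
a) Let $g$ be a square summable sequence on $\Z^3$ with values in a Hilbert space. Since $\int(1+L^2|k|^2)^{-2}\di k\le CL^{-3}$, Fourier inversion and the Cauchy--Schwarz inequality give
\begin{equation}\label{sob}
\sup_{b\in\Z^3}\|g(b)\|\le CL^{-3/2}\sum_{|\alpha|\le2}\|\delta^\alpha g\|_{\ell^2}.
\end{equation}
Apply this to the restrictions of the translates $\tau^bA$ to $[0,1]^3\times\R^3$, and use the local embedding $H^4\subset L^\infty$ in six dimensions. The result is $|A|_m\le C\|A\|_{m+6}$, so $\fA\subset\fB$. Schur's test bounds the operator norm of a kernel by $C|\cdot|_4$. Applied to the $x$-derivatives of the kernel, it also gives boundedness on $H^m(\R^3)$.

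In a product $AA'$, the $x$-derivatives fall on $A$ and the $y$-derivatives on $A'$. The operations $\partial_s$, $\delta_j$ and multiplication by $x_j-y_j$ obey Leibniz rules; for $\delta_j$ one factor is also translated. Each expression of order $m$ is thus a sum of products of two kernels whose orders add up to at most $m$. Direct integration shows that $\fB$ is an algebra. Estimating one factor in the Hilbert--Schmidt norm and the other in operator norm shows that $\fA$ is an ideal. If we always give the operator norm to the factor of lower order, we get
\[
\|AA'\|_m\le C_m\|A\|_m\|A'\|_m\qquad(m\ge20).
\]
The exponential series therefore converges in each of these norms, with the stated bound.

The claims about $\pA$ and $H_0$ are clear. By elliptic regularity and the identity $[x,R_z]=-2\im R_z\pA R_z$, the resolvent and all its iterated commutators with $x$ map $H^m(\R^3)$ to $H^{m+2}(\R^3)$, for every $m\in\Z$. They commute with lattice translations. Apply these bounds to $A(\cdot,y)$ for each $y$. Integrating in $y$ shows that $R_z\fA\subset\fA$. Taking the supremum in $y$ and using Sobolev's embedding shows that $R_z\fB\subset\fB$. Right multiplication is handled by taking adjoints, and the claim about $\cT$ follows.

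Finally, for $z_0\in\Gamma$ and every $k$,
\[
P_0=R_{z_0}^k\Big(-\frac1{2\pi\im}\oint_\Gamma(z-z_0)^{2k}R_z\di z\Big)R_{z_0}^k .
\]
So $P_0$ and its iterated commutators with $x$ map $H^{-2k}$ to $H^{2k}$. Their kernels then have bounded derivatives of all orders. Since $\delta_jP_0=0$, we obtain $P_0\in\fB$.

b) The bound on $\nabla f$ follows from \eqref{sob} as in a). With $h=x-y$,
\begin{equation}\label{line}
[f,A](x,y)=A(x,y)\int_0^1h\cdot\nabla f(y+\theta h)\di\theta .
\end{equation}
For fixed $h$ and $\theta$, take the $L^2$ norm in $y$, and then use the decay of $A$ in $h$. With the Leibniz rule this gives $[f,\fB]\subset\fA$. For \eqref{comm}, use \eqref{line} only in the terms where no derivative falls on $f(x)-f(y)$. The other terms contain derivatives of $f$ of orders $1$ to $m$.

c) We have $\rho_{\im[A,A']}(x)=\int G(x,y)\di y$, where
\[
G(x,y)=\im\big(A(x,y)A'(y,x)-A'(x,y)A(y,x)\big).
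\]
The function $G$ is real and antisymmetric, and it belongs to $\fA$. For a test function $g$,
\[
\int g\,\rho_{\im[A,A']}=\frac12\iint\big(g(x)-g(y)\big)G(x,y)\di x\di y=\int\nabla g\cdot\Xi,
\]
where
\[
\Xi(z)=\frac12\int\!\!\int_0^1h\,G\big(z+(1-\theta)h,\,z-\theta h\big)\di\theta\di h .
\]
Thus $\nabla v[\im[A,A']]=\lambda\Pi\,\Xi$, where $\Pi$ is the orthogonal projection onto gradient fields in $L^2(\R^3;\R^3)$. Minkowski's inequality gives $\|\Xi\|_2\le C\|\langle x-y\rangle^3G\|_2$. The same bound holds after applying $\partial_s$, $\delta_j$ and spatial derivatives. All of these commute with $\Pi$.

d) Differentiate under the integral and use the Cauchy--Schwarz inequality in $y$.
\end{proof}

For the screening problem it is convenient to express the response through the field instead of the potential. For a real vector field $F$ let
\[
(\cC F)(x,y)=P_0(x,y)\int_0^1h\cdot F(y+\theta h)\di\theta,\qquad h=x-y .
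\]
Then $\cC\nabla f=[f,P_0]$. As in the proof of b), $\cC$ is bounded from $L^2$ to the Hilbert--Schmidt class. Its values are anti-self-adjoint. Its adjoint is
\begin{equation}\label{Cstar}
(\cC^*A)(z)=\int\!\!\int_0^1h\,(\overline{P_0}\,A)\big(z+(1-\theta)h,\,z-\theta h\big)\di\theta\di h,
\end{equation}
where the product of kernels is pointwise. This field is real when $A$ is anti-self-adjoint. The susceptibility
\[
K=\cC^*\cT\cC
\]
is a bounded non-negative operator on $L^2(\R^3;\R^3)$, and it commutes with lattice translations. The same formulas define a bounded non-negative operator on periodic fields, with all inner products taken per unit cell.

\begin{proof}[Proof of Proposition \ref{p:screen}]
Writing out the kernels, we find for every test function $g$ that
\[
\int g\,\rho_{B(f)}=-\big\langle[g,P_0],\cT[f,P_0]\big\rangle_\HS=-\int\nabla g\cdot K\nabla f .
\]
Hence $\rho_{B(f)}=\dv K\nabla f$, and \eqref{screen} is equivalent to
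\begin{equation}\label{screen2}
\Pi(1+\lambda K)\nabla f=\nabla r .
\end{equation}
On gradient fields the operator on the left is bounded, self-adjoint and at least $1$. So there is a unique solution, and $\|\nabla f\|_2\le\|\nabla r\|_2$.

The map $\cT$ is bounded on $H^m(\R^6)$. By \eqref{comm} and Proposition \ref{p:kernel} d), $\|\rho_{B(f)}\|_{H^m}\le C\|\nabla f\|_{H^m}$. Since $\Delta f=\Delta r-\lambda\rho_{B(f)}$, induction on $m$ gives $\|\nabla f\|_{H^m}\le C_m\|\nabla r\|_{H^m}$. The solution map commutes with $\partial_s$ and $\delta_j$, so it preserves $\fV$.

The functional in \eqref{kappa} is $\int_{[0,1]^3}(e+\nabla u)\cdot(1+\lambda K)(e+\nabla u)$. It is at least $|e|^2+\|\nabla u\|_2^2$. It therefore has a unique minimizer, which is linear in $e$, and $\kappa\ge1$. The Euler--Lagrange equation shows that the periodic fields $d_j=(1+\lambda K)F_j$ satisfy
\begin{equation}\label{cell}
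\dv d_j=0,\qquad\int_{[0,1]^3}d_j=\kappa e_j .
\end{equation}
The first of these reads $-\Delta u_j=\lambda\rho_{B(x_j+u_j)}$. The induction above, with all norms taken over one cell, shows that $u_j$ is smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:macro}]
We first check that slowly varying factors commute with $K$ up to a small error. Let $a$ be one of the $a_j$, and let $F$ be a smooth periodic field. Then $\cC F\in\fB$, $a\fB\subset\fA$ and $a\in L^{-1}\fV$. In particular $\|\nabla a\|_2\le CL^{1/2}$.

The kernel of $\cC(aF)-a\,\cC F$ contains the difference $a(y+\theta h)-a(x)$. This is an integral of $\nabla a$ over a segment of length at most $|h|$, so the kernel lies in $L^{-1}\fA$. For $A\in\fB$ we also have
\[
[R_z,a]A=-R_z[H_0,a]R_zA\in L^{-1}\fA .
\]
Consequently,
\begin{equation}\label{slow}
\cT\cC(aF)-a\,\cT\cC F\in L^{-1}\fA .
\end{equation}
Moving $a$ through \eqref{Cstar} produces the difference $a(z+(1-\theta)h)-a(z)$, whose $L^2$ norm in $z$ is at most $|h|\,\|\nabla a\|_2$. Therefore
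\begin{equation}\label{slowK}
\|K(aF)-aKF\|_2\le CL^{1/2}.
\end{equation}

Write $\approx$ for equality up to an $L^2$ error of at most $CL^{1/2}$. We have $\nabla f^\sharp\approx\sum_ja_jF_j$. By \eqref{slowK}, $(1+\lambda K)\nabla f^\sharp\approx\sum_ja_jd_j$. By \eqref{cell}, $d_j=\kappa e_j+\curl b_j$ for a smooth periodic field $b_j$. Moreover $a_j\curl b_j\approx\curl(a_jb_j)$, and $\Pi$ annihilates curls. Using \eqref{poisson} we obtain
\[
\Pi(1+\lambda K)\nabla f^\sharp\approx\Pi\big[(\kappa\nabla V)(s,\cdot/L)\big]=\nabla U_L .
\]
Comparison with \eqref{screen2} gives $\nabla f_1\approx\nabla f^\sharp$, which proves the first claim.

For the second, put $A_1=-\cT\cC(\nabla f_1-\sum_ja_jF_j)$. The two resolvents in \eqref{T} make $\cT$ bounded from $L^2(\R^6)$ to $H^1(\R^6)$, so $\|A_1\|_{H^1}\le CL^{1/2}$. By definition,
\[
B(f_1)=[A_1,P_0]-\sum_j[\cT\cC(a_jF_j),P_0].
\]
By \eqref{slow}, and since $[a_j,P_0]\in L^{-1}\fA$, the $j$-th term $-[\cT\cC(a_jF_j),P_0]$ equals $a_jB_j$ modulo $L^{-1}\fA$.
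\end{proof}

\section{Energy estimate}\label{sec:energy}

To prove Proposition \ref{p:energy} we need a solution that is regular enough to justify the computation. In the following lemma the constants may depend on $\eps$ and $L$.

\begin{lemma}[Local existence and continuation]\label{l:local}
Equation \eqref{Qeq} has a unique maximal solution. Along it $\gamma$ is an orthogonal projection, $\rho_Q$ is $C^1$ into $\dot H^{-1}$, and $\eps\dot\rho_Q=-\dv J_Q$. If $\|Q\|_{H^1}+\|\nabla\Phi\|_2$ is bounded on the maximal interval, then that interval is $[0,T]$.
\end{lemma}

\begin{proof}
The free evolution $Q\mapsto\e^{-\im sH_0/\eps}Q\e^{\im sH_0/\eps}$ is a bounded strongly continuous group on $H^3(\R^6)$. Since $\im[H_0,g]=\pA\cdot\nabla g+\nabla g\cdot\pA$, it satisfies $\eps\dot\rho=-\dv J$. Also $\|J_Q\|_2\le C\|Q\|_{H^3}$. So it is a strongly continuous group on $\cX$.

For $m=2,3$, Sobolev's inequalities show that $\Phi\in\dot H^1$ acts on $H^m(\R^3)$ with norm at most $C\|\nabla\Phi\|_{H^{m-1}}$. Together with \eqref{comm} this gives
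\begin{equation}\label{nonlin}
\|[\Phi,P_0+Q]\|_{H^m}\le C\|\nabla\Phi\|_{H^{m-1}}\big(1+\|Q\|_{H^m}\big),\qquad m=2,3.
\end{equation}
A commutator with a potential has zero density, and $\|\nabla v[Q]\|_{H^2}\le C\|Q\|_\cX$. The nonlinearity is therefore a bounded polynomial of degree two on $\cX$, continuous in $s$.

The contraction principle now gives a unique maximal solution, which can stop before $T$ only if its norm in $\cX$ blows up \cite[Theorem 6.1.4]{Pa}. The continuity equation follows from Duhamel's formula, because the nonlinearity has zero density. The potential $\Phi(s)$ is bounded and continuous in $s$. By uniqueness for the linear equation, $\gamma$ is $P_0$ conjugated by the unitary propagator of $H_0+\Phi$. So it is an orthogonal projection.

It follows that $Q=P_0Q+QP_0+Q^2$. Here $\rho_{Q^2}=\sum_l|Q\psi_l|^2$ for any orthonormal basis $(\psi_l)$. We use Proposition \ref{p:kernel} d) and the bound $\||\psi|^2\|_{H^k}\le C\|\psi\|_{H^{k+1}}^2$, valid for $k=0,1$. They give
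\begin{equation}\label{rhoH}
\|\rho_Q\|_{H^k}\le C\big(1+\|Q\|_{H^{k+1}}\big)^2,\qquad k=0,1.
\end{equation}
Suppose that $\|Q\|_{H^1}+\|\nabla\Phi\|_2$ is bounded. By \eqref{rhoH} with $k=0$, $\nabla\Phi$ is bounded in $H^1$. Then \eqref{nonlin} and Gronwall's lemma bound $Q$ in $H^2$. Repeating these two steps with $k=1$ bounds $Q$ in $H^3$. The norm $\|\rho_Q\|_{\dot H^{-1}}$ is controlled by $\|\nabla\Phi\|_2$ and $U$, so there is no blow-up.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:energy}]
We work on the maximal interval. Put
\[
X=\gamma-P,\qquad Z=W^*XW,\qquad w=\Phi-\varphi=r+v[X],
\]
and define the relative energy
\[
\cE=\cE_1+\cE_2,\qquad \cE_1=\big\||H_0|^{1/2}Z\big\|_\HS^2,\qquad \cE_2=\frac1{2\lambda}\|\nabla w\|_2^2 .
\]
Because of the gap, $|H_0|$ is comparable to $\langle p\rangle^2$. Since $W$ and $W^*$ are uniformly bounded on $H^1$,
\begin{equation}\label{coercive}
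\|X\|_{H^1}^2+\|\nabla w\|_2^2\le C\cE .
\end{equation}

\emph{Step 1: the derivative of $\cE_1$.}
For an operator $A$ write $A^\od=[[A,P_0],P_0]$ and $A^\dg=A-A^\od$. Since $P_0+Z$ is a projection, $Z^2=Z-P_0Z-ZP_0$. This operator commutes with $P_0$, and
\begin{equation}\label{Zsq}
Z^\dg=(1-2P_0)Z^2 .
\end{equation}
Hence $H_0Z^\dg H_0$ is trace class, and
\begin{equation}\label{E1}
\cE_1=\Tr H_0Z^\dg=\big\||H_0|^{1/2}Z^\dg|H_0|^{1/2}\big\|_1,
\end{equation}
where $\|\cdot\|_1$ here is the trace norm. By \eqref{Y}, the equation for $Z$ is
\[
\im\eps\dot Z=[H_0,Z]+[M,P_0+Z],\qquad M=M_1+M_2,
\]
with $M_1=\varphi+Y$ and $M_2=W^*wW$. Each $M_k$ is bounded on $H^3(\R^3)$, and $[M_k,P_0]\in H^3(\R^6)$. We use these two facts only qualitatively.

In the interaction picture of $H_0$, the kernel $Z$ is $C^1$ into $H^3(\R^6)$. By \eqref{Zsq}, $H_0Z^\dg H_0$ is then $C^1$ into the trace class. Passing to this picture does not change $\cE_1$, so we may differentiate \eqref{E1}. The diagonal part of $[M,P_0+Z]$ is $[M^\dg,Z^\dg]+[M^\od,Z^\od]$. Each product below is either a bounded operator times a trace class operator, or a product of two Hilbert--Schmidt operators. Cyclicity therefore gives
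\[
\eps\dot\cE_1=I(M_1)+I(M_2),\qquad I(M)=\Tr\big(\im[M,H_0]^\dg Z^\dg\big)+\Tr\big(\im[M^\od,H_0]Z^\od\big).
\]

\emph{Step 2: the work done by the field.}
We have $\im[H_0,\varphi]=\pA\cdot\nabla\varphi+\nabla\varphi\cdot\pA$ with $\|\nabla\varphi\|_\infty\le C\eps$. Also $[H_0,Y]\in\eps\fA$. Thus
\[
\big\||H_0|^{-1/2}[M_1,H_0]|H_0|^{-1/2}\big\|\le C\eps .
\]
By \eqref{E1}, the first term of $I(M_1)$ is at most $C\eps\cE_1$ in absolute value. The second term is linear in $Z$, and this is where the expansion is used. Indeed $M_1^\od=[D,P_0]\in\eps^n\fA$. Altogether,
\begin{equation}\label{I1}
|I(M_1)|\le C\eps\,\cE+C\eps^nL^{3/2}\cE^{1/2}.
\end{equation}

\emph{Step 3: the back reaction.}
Write $WH_0W^*=H_0+Y'$, where $Y'\in\eps\fA$. Then
\[
[M_2,H_0]=W^*[w,H_0+Y']W .
\]
This operator becomes Hilbert--Schmidt after right multiplication by $\langle p\rangle^{-3}$. To see this, use \eqref{comm}, the fact that $\nabla w\in H^1$, and the fact that $\langle p\rangle^{-2}$ is square integrable in three dimensions. Its product with each block of $Z$ is therefore trace class, and
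\begin{equation}\label{I2}
I(M_2)=\Tr\big(\im[M_2,H_0]Z\big)=-\int\nabla w\cdot J_X+\Tr\big(\im[w,Y']X\big).
\end{equation}
By \eqref{comm} with $m=1$ and \eqref{coercive}, the last trace is bounded by
\[
C\eps\|\nabla w\|_2\|X\|_\HS\le C\eps\,\cE .
\]
The first term in \eqref{I2} has no small factor. It will cancel against the derivative of $\cE_2$.

\emph{Step 4: the derivative of $\cE_2$.}
Lemma \ref{l:local} and \eqref{Peq} give
\[
\eps\dot\rho_X=-\dv J_X-\rho_{\im WDW^*}.
\]
Since $w=r+v[X]$, it follows that
\begin{equation}\label{E2}
\eps\dot\cE_2=\int\nabla w\cdot J_X+\frac1\lambda\int\nabla w\cdot\nabla\big(\eps\dot r-v[\im WDW^*]\big).
\end{equation}
We have $WDW^*=[WM_1^\od W^*,P]$. By Proposition \ref{p:kernel} c), $v[\im WDW^*]\in\eps^n\fV$. As $r\in\eps^n\fV$ too, the last integral in \eqref{E2} is bounded by $C\eps^nL^{3/2}\cE^{1/2}$.

\emph{Step 5: conclusion.}
When we add $\eps\dot\cE_1$ and $\eps\dot\cE_2$, the terms containing $J_X$ cancel. After division by $\eps$, the bounds \eqref{I1}--\eqref{E2} leave
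\[
\dot\cE\le C\cE+C\eps^{n-1}L^{3/2}\cE^{1/2}\le C\cE+C\eps^{2n-2}L^3 .
\]
No smallness of $\cE$ was needed, which is why $L$ may be arbitrarily large. Since $\cE(0)=0$, Gronwall's lemma gives $\cE\le C\eps^{2n-2}L^3$ on the maximal interval. By \eqref{coercive} this is the asserted estimate. It also bounds $\|Q\|_{H^1}+\|\nabla\Phi\|_2$, so by Lemma \ref{l:local} the maximal interval is $[0,T]$.
\end{proof}

\end{document}
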